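\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\A{\mathcal{A}}
\def\E{\mathcal{E}}
\def\K{\mathcal{K}}
\def\T{\mathcal{T}}
\def\ba{\mathbf{a}}
\def\sJ{\mathsf{J}}
\def\sN{\mathsf{N}}
\def\sM{\mathsf{M}}
\def\sR{\mathsf{R}}
\def\sC{\mathsf{C}}
\def\eps{\varepsilon}
\def\Hin{H_{\mathrm{in}}}
\def\Hout{H_{\mathrm{out}}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{On Optimal Exponents for Multilinear Oscillatory Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study multilinear oscillatory integrals whose phase is a quadratic form with integer coefficients. Modulo $1$, the optimal decay exponent can be any real number computable in polynomial time. The critical Lebesgue exponent can be any lower semicomputable real number $\ge1$. For five functions, in one fixed dimension, no algorithm decides whether the optimal decay exponent exceeds a given integer.
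\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the forms
$$I(\lambda P;f_1,\dots,f_n)=\int_{[0,1]^{n\kappa}}e^{2\pi i\lambda P(x)}\prod_{j=1}^nf_j(x_j)\,dx,\qquad x=(x_1,\dots,x_n)\in(\R^\kappa)^n,$$
and the best exponents $\gamma$ and $p$ in the inequality
\begin{equation}\label{decay}
|I(\lambda P;f_1,\dots,f_n)|\le C\lambda^{-\gamma}\|f_1\|_p\prod_{j=2}^n\|f_j\|_\infty,\qquad\lambda\ge1.
\end{equation}
These are the forms of Christ, Li, Tao and Thiele \cite{CLTT} for the simplest family of projections, those onto mutually orthogonal subspaces.

For various families of projections, \cite{CLTT} and the work of Christ and Oliveira e Silva \cite{CO} show that a nondegenerate polynomial phase yields \emph{some} positive exponent. The next problem is to find the best one. Christ mentions this problem in \cite{C1}. In \cite{C2} he poses it, for the forms above with analytic phases and $p=\infty$, as the first of four questions. He also asks how far the $L^\infty$ norms can be weakened without loss in $\gamma$. We show that, already for quadratic phases, the answers can be transcendental, and in the second case noncomputable.

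\subsection{Review}
If $n=2$ and $P$ is quadratic, the best $\gamma$ is half the rank of the mixed Hessian. For larger $n$, Phong, Stein and Sturm \cite{PSS} and Gilula, Gressman and Xiao \cite{GGX} read off sharp decay exponents from Newton polyhedra, in restricted ranges of Lebesgue exponents. Bounded functions behave less simply: $x_1x_2+x_2x_3$ has exponent $1$, whereas $x_1x_2+x_2x_3+x_3x_1$ has exponent $\frac12$ \cite{C2}. Without oscillation, the admissible Lebesgue exponents are described by a rational polytope \cite{BCCT}, which is computable for rational data \cite{CDKSY}. We know of no published example of a polynomial phase for which the best $\gamma$ with $p=\infty$ is irrational.

The closest earlier results lie in information theory. Li \cite{Li}, K\"uhne and Yashfe \cite{KY}, and Yashfe \cite{Y} proved undecidability theorems for entropy regions. Very recently, a threshold problem for index coding was shown to be undecidable \cite{U1}, and the finite sharp constants in a class of entropy inequalities were identified with the positive lower semicomputable reals \cite[Theorem 12]{U2}. These are entropic counterparts of Theorems \ref{five} and \ref{critical} below. We use none of these results. Characterizing a set of invariants by semicomputability follows Hochman and Meyerovitch \cite{HM}.

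We need two standard facts from additive combinatorics \cite[Chapters 2 and 6]{TV}. The first is the graph lemma behind the Balog--Szemer\'edi--Gowers theorem. The second collects inequalities of Ruzsa and Pl\"unnecke.

\begin{theorem}\label{paths}
There is an absolute constant $C$ with the following property. If $K\ge2$ and $E\subset A\times B$ has at least $|A||B|/K$ elements, then there are $A'\subset A$ and $B'\subset B$, of density at least $K^{-C}$, such that for each $(u,v)\in A'\times B'$ at least $K^{-C}|A||B|$ pairs $(u',v')$ satisfy $(u,v'),(u',v'),(u',v)\in E$.
\end{theorem}

\begin{theorem}\label{ruzsa}
Nonempty finite subsets of an abelian group satisfy $|A-B||S|\le|A-S||B-S|$. If $|S-S|\le K|S|$, then $|S+S|$ and $|S+S-S|$ are at most $K^3|S|$.
\end{theorem}

\subsection{Results}
From now on a \emph{phase} is a quadratic form with integer coefficients. Let $\gamma_p(P)$ be the largest $\gamma$ for which \eqref{decay} holds, and put $\gamma(P)=\gamma_\infty(P)$. Let $p(P)$ be the least $p\in[1,\infty]$ with $\gamma_p(P)=\gamma(P)$. Both extrema are attained, by Lemma \ref{limit}.

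A real number is \emph{computable in polynomial time} if it can be found to within $2^{-k}$ in time polynomial in $k$. Examples are $\pi$, $e$, and all real algebraic numbers. It is \emph{lower semicomputable} if it is the limit of a computable nondecreasing sequence of rationals. Such a number need not be computable; an example is the sum of $2^{-\ell}$ over those $\ell$ for which the $\ell$th Turing machine halts.

In the first two theorems, $n_0$ is an absolute constant.

\begin{theorem}\label{real}
For every real $\xi$ computable in polynomial time there are $\kappa$ and a phase $P$ on $(\R^\kappa)^{n_0}$ with $\gamma(P)\equiv\xi\pmod1$.
\end{theorem}

\begin{theorem}\label{critical}
For $1\le p<\infty$ the following are equivalent.
\begin{itemize}
\item[(i)] $p$ is lower semicomputable.
\item[(ii)] $p=p(P)$ for some phase with $n=n_0$ and $\gamma(P)\in\Z$.
\item[(iii)] $p=p(P)$ for some phase with $\gamma(P)\in\Q$.
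\end{itemize}
\end{theorem}

\begin{theorem}\label{five}
There are an integer $N$ and an algorithm which assigns to every Turing machine a phase $P$ on $(\R^{7N})^5$, such that $\gamma(P)>6N$ if the machine halts and $\gamma(P)=6N$ if it does not.
\end{theorem}

In particular, take a machine that searches for a contradiction in ZFC. If ZFC is consistent, the resulting five-linear inequality with $\gamma=6N$ is sharp, but ZFC cannot prove it sharp.

The proofs pass from oscillatory integrals to a counting problem modulo a prime, from there to approximate groups, and from there to approximate solutions of noncommutative polynomial equations. Such equations can carry out computations. The last two steps lose a fixed power of the error. Section \ref{losses} absorbs this loss with a bounded number of functions, so that the exponents are determined exactly.

Rational matrices act on $\F_q^m$ by reduction when $q$ is a large prime, and on $\Q^m\otimes V$ through the first factor. Norms $\|g\|_p$ on a finite set refer to the uniform probability measure. Constants $C$, and those implicit in $\lesssim$ and $\asymp$, may depend on the fixed data, but never on $\lambda$, $q$ or $K$.

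\section{First reduction}

Let $\A_p(\lambda)$ be the supremum of $|I(\lambda P;f_1,\dots,f_n)|$ when $\|f_1\|_p\le1$ and $\|f_j\|_\infty\le1$ for $j\ge2$. Translating the cube of integration changes $P$ by an affine function, and so does not affect $\A_p$.

\begin{lemma}\label{limit}
For every phase there are numbers $\gamma_p$, and a constant $C$ independent of $p$, such that $\A_p(\lambda)=\lambda^{-\gamma_p+o(1)}$ and $\A_p(\lambda)\le C\lambda^{-\gamma_p}$. The set $\{p:\gamma_p=\gamma_\infty\}$ is a closed interval $[p(P),\infty]$. If $\gamma_\infty$ is rational and $p(P)<\infty$, then $p(P)$ is lower semicomputable.
\end{lemma}

\begin{proof}
By dilating and then covering with unit cubes, $\A_p(\lambda)\asymp\A_p(\lambda')$ whenever $\lambda\asymp\lambda'$. Let $m=n\kappa$. For any integer $q\ge1$, let $\A'_p(q)$ be the corresponding norm of the discrete form
$$q^{-m}\sum_{w\in(\Z/q\Z)^m}e^{2\pi iP(w)/q}\prod_jg_j(w_j).$$
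Write $x=(w+\theta)/q$, with $w\in\{0,\dots,q-1\}^m$ and $\theta\in[0,1)^m$. For fixed $\theta$ the function $qP(x)-P(w)/q$ is affine in $w$. Integrating in $\theta$ gives $\A_p(q)\le\A'_p(q)$. Conversely,
$$P(w)/q=qP(x)+\big(P(\theta)/q-\nabla P(x)\cdot\theta\big).$$
The exponential of the bracket is smooth in $(x,\theta)$, uniformly in $q$. On $[0,1]^{2m}$ it is therefore a sum of characters whose coefficients are bounded in $\ell^1$. Each character is a product of unimodular functions of the $x_j$, because $\theta_j$ is a function of $x_j$. Thus $\A'_p(q)\lesssim\A_p(q)$.

Let $q_1=r_1^2$ and $q_2=r_2^2$ be coprime. Let $\bar r_1$ be the inverse of $r_1$ modulo $q_2$, and $\bar r_2$ that of $r_2$ modulo $q_1$. The substitution $w=q_2\bar r_2w'+q_1\bar r_1w''$ gives
$$P(w)/(q_1q_2)\equiv P(w')/q_1+P(w'')/q_2\pmod1.$$
Testing on tensor products, we get $\A'_p(q_1q_2)\ge\A'_p(q_1)\A'_p(q_2)$. Take $q_1,q_2$ to be powers of $4$ and $9$. It follows that $C\A_p(\lambda\mu)\ge\A_p(\lambda)\A_p(\mu)$ for all $\lambda,\mu\ge1$, with an integer $C$ independent of $p$. Fekete's lemma, applied to $\A_p/C$, gives the first assertion. The second follows from the monotonicity and continuity of $\|f_1\|_p$ in $p$ for bounded $f_1$.

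Finally, a rational $p\ge1$ is less than $p(P)$ exactly when $\A_p(\lambda)>C\lambda^{-\gamma_\infty}$ for some integer $\lambda$. Such a strict inequality is witnessed by step functions with rational data, and can be verified numerically. So these rationals can be enumerated by an algorithm.
\end{proof}

Henceforth $q$ is a large prime. A \emph{scheme} is a list of pairs $(X_j,A_j)$, $1\le j\le n$, of rational linear maps defined on $\Q^m$. We write $0$ for the map to the zero space. A set $E\subset\F_q^m$ is \emph{admissible} if, for each $j$, the restriction of $A_j$ to $E$ is a function of $X_j$. This is a variant of the guessing games of Riis \cite{R}. Put
$$M_p(q)=\sup_{E,g}\sum_{w\in E}g(X_1w),\qquad M_p^*(q)=\sup_{F_1,\dots,F_n}\sum_{w\in\F_q^m}\prod_{j=1}^nF_j(X_jw,A_jw).$$
In the first supremum $E$ is admissible, $g\ge0$ and $\|g\|_p\le1$. In the second $F_j\ge0$, and $x\mapsto(\sum_aF_j(x,a)^2)^{1/2}$ has norm at most $1$, in $L^p$ for $j=1$ and in $L^\infty$ for $j\ge2$.

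\begin{lemma}\label{transfer}
{\rm(a)} If $(X_1,\dots,X_n)$ is invertible, there is an explicit phase with $n$ functions such that
$$q^{-m}M_p(q)\lesssim\A_p(q)\lesssim q^{-m}M^*_p(q).$$
This holds for $p=\infty$, and for all $p$ if $A_1=0$.

{\rm(b)} For any scheme with $A_1=0$ there are a phase with $2n+2$ functions and an integer $m'$ such that $\A_p(q)\asymp q^{-m'}M_p(q)$ for all $p$.
\end{lemma}

\begin{proof}
(a) We may assume that $X_jw=w_j$ is a block of coordinates and that the $A_j$ are integer matrices. The function $f_j$ will depend on $(x_j,s_j)$, where $s_j$ ranges over the unit cube centered at $0$ in the target of $A_j$. Set
$$P=\sum_js_j\cdot A_jx.$$
The blocks can be given equal dimensions by adjoining variables absent from $P$. Then
$$I(qP;f_1,\dots,f_n)=\int\prod_j\Phi_j(x_j,qA_jx)\,dx,\qquad\Phi_j(x_j,\zeta)=\int f_j(x_j,s)e^{2\pi is\cdot\zeta}\,ds.$$
Write $x=(w+\theta)/q$ as before. For fixed $\theta$, let
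$$F_j(w_j,a)^2=\sum_{b\equiv a\ (\mathrm{mod}\ q)}|\Phi_j(x_j,b+A_j\theta)|^2.$$
The integrand is at most $\prod_jF_j(w_j,A_jw)$ in modulus. By Parseval's identity, $\sum_aF_j(w_j,a)^2=\|f_j(x_j,\cdot)\|_2^2$. Summing in $w$ and integrating in $\theta$ proves the upper bound.

For the lower bound, regard an admissible $E$ as a subset of $\{0,\dots,q-1\}^m$. Split it into boundedly many parts according to the integer parts of the vectors $A_jw/q$. Keep the part contributing most to $\sum g(w_1)$. On it, $A_jw=\sigma_j(w_j)$ holds over $\Z$, for some functions $\sigma_j$. Take
$$f_j(x_j,s)=e^{-2\pi is\cdot\sigma_j(w_j)}\prod_l(1-2|s^{(l)}|),$$
where $s^{(l)}$ are the coordinates of $s$, and multiply $f_1$ by $g(w_1)$. Every $\Phi_j$ is nonnegative. Their product is $\gtrsim g(w_1)$ when $w$ lies in the chosen part and $|\theta|$ is less than a small constant.

(b) Adjoin variables $c=(c_1,c_2,c_2',\dots,c_n,c_n')$, and consider the scheme
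$$(X_1w+c_1,0);\quad(X_jw+c_j,A_jw),\ (X_jw+c_j',A_jw)\ \ (j\ge2);\quad(w,0);\quad(0,c),\ (0,c).$$
Part (a) applies to it. Taking $c=0$ shows that its $M_p$ is at least the original $M_p$. It remains to see that its $M^*_p$ is at most the original $M_p$.

Fix $c$. For $j\ge2$, the two functions attached to $j$ have a product $G_j(x,a)=F_j(x+c_j,a)F'_j(x+c'_j,a)$ with $\sum_aG_j(x,a)\le1$. As in H\aa stad's Fourier decoding \cite{H}, choose independent random functions $\sigma_j$ with $\Pr[\sigma_j(x)=a]\ge G_j(x,a)$. The set $\{w:A_jw=\sigma_j(X_jw)\text{ for all }j\ge2\}$ is admissible. Taking expectations, the sum over $w$ of the first $2n$ factors is at most $M_p(q)$. The last two factors depend only on $c$, and their product has sum at most $1$.
\end{proof}

All our lower bounds come from linear conditions on digits.

\begin{lemma}\label{digits}
Let $\E\subset\Q^m\otimes\Q^t$ be a subspace with $\E\cap\ker X_j\subset\ker A_j$ for all $j$. Let $d_1$ be the dimension of the target of $X_1$. Then $M_p(q)\gtrsim q^\beta$, where
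$$\beta=\frac{\dim\E}t+\frac1p\Big(d_1-\frac{\dim X_1\E}t\Big).$$
\end{lemma}

\begin{proof}
We may assume that all matrices are integral. Let $b=\lfloor q^{1/t}\rfloor$. The homomorphism $\Z^t\to\F_q$, $z\mapsto\sum_{i<t}z_ib^i$, does not vanish when $0<\max|z_i|<b$. Apply it to the integer points of $\E$ of norm at most $cb$, with $c$ small. The image $E$ is admissible, $|E|\gtrsim b^{\dim\E}$, and $|X_1E|\lesssim b^{\dim X_1\E}$. Take for $g$ the normalized indicator of $X_1E$.
\end{proof}

\section{Second reduction}

This step finds algebraic structure in large admissible sets. \emph{From now on $K\ge\log^2q$}, and $q$ is large in terms of all dimensions and matrices in play.

If $A,S\subset\F_q^N$ and $|A-S|\le K|S|$, then
\begin{equation}\label{cover}
A\text{ is covered by }K^2\text{ translates of }S.
\end{equation}
Indeed, by averaging over $A-S$, some translate of $S$ contains a proportion $1/K$ of any given subset of $A$. So a greedy covering stops within $1+K\log|A|$ steps.

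Fix a rational surjection $L:\Q^N\to\Q^d$ and a finite set $\T$ of invertible rational $N\times N$ matrices. Put $Q=q^d$. We call $S\subset\F_q^N$ a \emph{$K$-graph} if $L$ is injective on $S$, $|S|\ge Q/K$, and each of the sets $S+S$, $-S$ and $TS$ ($T\in\T$) is covered by at most $K$ translates of $S$.

\begin{lemma}\label{bsg}
Let $E$ be a set of at least $Q^2/K$ pairs $(u,v)\in\F_q^N\times\F_q^N$. Suppose that $L$ is injective on the set $S_1$ of values of $u$, and that each of $v$, $u+v$ and $u+Tv$ $(T\in\T)$ takes at most $KQ$ values on $E$. Then $S_1$ contains a $K^C$-graph, with $C$ absolute.
\end{lemma}

\begin{proof}
The sets of values of $u$ and $v$ have sizes between $Q/K^2$ and $KQ$. Let $S,S'$ be their subsets given by Theorem \ref{paths}. For $T\in\T\cup\{1\}$ and $(u,v)\in S\times S'$, the identity
$$u+Tv=(u+Tv')-(u'+Tv')+(u'+Tv)$$
gives $K^{-C}Q^2$ distinct representations of $u+Tv$ by triples from a set of size at most $KQ$. Hence $|S+TS'|\le K^CQ$. By Theorem \ref{ruzsa},
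$$|S-TS|\le|S+TS'|\,|S+S'|/|S'|\le K^C|S|.$$
The case $T=1$ then bounds $|S+S|$ and $|S+S-S|$ by $K^C|S|$. Now apply \eqref{cover}.
\end{proof}

\section{Third reduction}\label{third}

A \emph{system} is a finite set of polynomial equations, with integer coefficients, in noncommuting unknowns $a_1,a_2,\dots$. A \emph{linear solution} consists of endomorphisms of a nonzero finite-dimensional rational vector space which satisfy the equations. A \emph{$K$-solution} on $V=\F_q^D$ consists of arbitrary maps $a_i:V\to V$ such that each $a_i(v+v')-a_i(v)-a_i(v')$ takes at most $K$ values, as does the difference of the two sides of each equation. Monomials are interpreted as compositions.

For a map $F$ on a finite set, let $[F]$ be the logarithm of the number of its values, and let $[F,F']$ refer to the joint map. Then $[F,F']\le[F]+[F']$, and applying a function to $F$ does not increase $[F]$. Repeated use of approximate additivity shows that in a $K$-solution
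\begin{equation}\label{rule}
[a_iF-j\,a_iF']\le[F-jF']+|j|\log K,\qquad j\in\Z.
\end{equation}
For the same reason, expanding the brackets in a fixed expression changes it by a map with $K^C$ values. We may therefore use bracketed expressions freely. We may also use unknowns $V^a\to V^b$, which stand for matrices of unknowns; for these \eqref{rule} holds with $C|j|$ in place of $|j|$.

We now attach matrices to a system. Introduce an unknown $a_w$ for each final segment $w$ of a monomial, with the equations $a_{iw}=a_ia_w$. Renumber the unknowns as $a_1,\dots,a_r$, listing the original ones first, and put $a_0=1$. The system becomes
\begin{equation}\label{quad}
\sum_{i,j=0}^rc_{ij}\,a_ia_j=0,\qquad c_{ij}\in\Z^s.
\end{equation}
By \eqref{rule}, a $K$-solution of \eqref{quad} gives a $K^C$-solution of the original system.

Let $\Hin,H_0,\dots,H_{r+1}$ be copies of $\Q^{r+1}$, with coordinates $y_0,\dots,y_r$ and basis $\mathbf e_0,\dots,\mathbf e_r$. Let $\Hout=\Q^{r+1}\oplus\Q^s$, and let $H$ be the direct sum of all these spaces. Let $L:H\to\Q^d$ be the direct sum of the maps $y\mapsto y_0$ on the copies of $\Q^{r+1}$ and the first projection on $\Hout$. Define maps $\Q^{r+1}\to\Hout$ by
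$$B_jy=\Big(y_0\mathbf e_j,\sum_ic_{ij}y_i\Big)\quad(0\le j\le r),\qquad B_{r+1}y=(y,0).$$
Let $Y$ send $\Hin$ diagonally into $\bigoplus H_j$, send $H_j$ into $\Hout$ by $B_j$, and annihilate $\Hout$. Let $Z$ act on the summands by distinct integers $\ge3$. Take $\T=\{Z,2+Y\}$. Write $\ba(v)=(v,a_1v,\dots,a_rv)\in\Hin\otimes V$.

\begin{lemma}\label{graph}
{\rm(a)} Let $V=\F_q^D$, and let $S\subset H\otimes V$ be a $K$-graph. There is a $K^C$-solution on $V$ such that the intersection of $\Hin\otimes V$ with any translate of $S$ is covered by $K^C$ translates of $\ba(V)$. The constant $C$ is independent of $D$. The same holds if $H$ is given a further summand on which $Y=0$, $Z$ is a new integer $\ge3$, and $L$ is any surjection onto a further summand of the target.

{\rm(b)} Suppose that endomorphisms $a_i$ of a rational space $V$ satisfy the equations on a subspace $V'$. Then $H\otimes V$ has a $\T$-invariant subspace $\Gamma\supset\ba(V')$ on which $L$ is injective, with $\dim\Gamma=d\dim V-(r+3)\codim V'$.
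\end{lemma}

\begin{proof}
(a) Call a map into $H\otimes V$ \emph{tame} if its image is covered by $K^C$ translates of $S$. Sums and negatives of tame maps are tame, and so are their compositions with members of $\T$. For a fixed integer $j\neq0$ we have $|S-j\cdot S|\le K^C|S|$, so \eqref{cover} shows that division by $j$ also preserves tameness. Thus any fixed element of the algebra generated by $\T$ over $\Q$ preserves tameness, with constants independent of $D$. This algebra contains the projections $\Pi_{\rm in},\Pi_j$ onto the summands, and hence the maps $Y\Pi_jY\Pi_{\rm in}=B_j\Pi_{\rm in}$. A translate of $S$ meets $\ker L$ at most once, so a tame map annihilated by $L$ takes at most $K^C$ values.

By \eqref{cover}, the target of $L$ is covered by $K^2$ translates of $LS$. So $L$ has a tame right inverse $\sigma$. Define the maps $a_i$ by $\ba(v)=\Pi_{\rm in}\sigma(v,0,\dots,0)$. The maps
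$$\ba(v+v')-\ba(v)-\ba(v')\quad\text{and}\quad\sum_{j=0}^rB_j\ba(a_jv)-B_{r+1}\ba(v)=\Big(0,\sum_{i,j}c_{ij}a_ia_jv\Big)$$
are tame and annihilated by $L$. So is $y-\ba(y_0)$, as $y$ ranges over the intersection in the statement. This proves (a).

(b) Give the unknowns $a_w$ their evident values. Take $\ba(V')$ in each copy of $V^{r+1}$, and $\{(y,\sum c_{ij}a_iy_j):y\in V^{r+1}\}$ in $\Hout\otimes V$. Each $B_j$ maps the former into the latter. Let $\Gamma$ be the direct sum.
\end{proof}

The systems we use come from the next lemma, which is proved in \S\ref{last}.

\begin{lemma}\label{machine}
Let $(\rho_k)_{k\ge0}$ and $(b_k)_{k\ge0}$ be bounded sequences of nonnegative integers, computable in time polynomial in $k$. Suppose that either all $\rho_k=1$ or all $\rho_k\ge3$, and that
$$\alpha=\sum_{k\ge0}2^{-k-1}b_k\omega_k<\infty,\qquad\text{where }\omega_k=\prod_{l<k}\frac{\rho_l}2.$$
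Then there is a system, with unknowns including $z$ and $\chi$, with these properties.
\begin{itemize}
\item[(a)] In a $K$-solution on $V=\F_q^D$, every fiber of $z$ has at most $K^C|\chi(V)|^\alpha$ points. The constant $C$ is independent of $D$.
\item[(b)] For every $\delta>0$ there is $t\ge1$ such that in every sufficiently large dimension there is a linear solution with $\rank\chi=t$, $\ker z\subset\ker\chi$, and $\dim\ker z\ge(\alpha-\delta)t$. If all $\rho_k=1$, then dimension $D_0t$ suffices, with an integer $D_0$ independent of $\delta$.
\item[(c)] The sequences may depend on a parameter $\ell\ge0$, provided that they are uniformly bounded and that one algorithm computes $\rho_k,b_k$ from $k$ and $\min(k,\ell)$ in time polynomial in $k$. Then $D_0$ is independent of $\ell$, and the system depends on $\ell$ only through its coefficients, which are polynomials in $\ell$.
\end{itemize}
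\end{lemma}

\section{Handling the losses}\label{losses}

The exponent in $K^C$ depends on the system. We first make it absolute by a tensor power argument. We then overcome it by repeating the same conditions a bounded number of times.

\begin{proposition}\label{main}
Fix a system, an integer $D\ge1$, and numbers $p\in[1,\infty]$ and $\beta$. Suppose that for every $K$-solution on any $V$, every fiber $\Omega$ of $a_1$, and every $g\ge0$ on $V$,
\begin{equation}\label{hyp}
\sum_{v\in\Omega}g(a_2v)\le K^C|V|^\beta\|g\|_p,
\end{equation}
with $C$ independent of $\dim V$. Then there are a phase $P$ with $n_0$ functions and an integer $m$ such that $\gamma_p(P)\ge m-D\beta$, while
\begin{equation}\label{sharp}
\gamma_{\tilde p}(P)\le m-\frac D{\dim V}\Big(\dim\ker a_1+\frac1{\tilde p}\codim a_2(\ker a_1)\Big)
\end{equation}
for every linear solution on a space $V$ and every $\tilde p\in[1,\infty]$.
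\end{proposition}

\begin{proof}
Integers $R$ and $n_1$ will be chosen below. We work in $\widetilde H=(H\otimes\Q^D)^R$, where $L,Y,Z$ act on each factor. Let $U$ permute the factors cyclically. Take $\T=\{Z,2+Y,U\}$, and note that now $Q=q^{dDR}$. Let $W$ be the subspace $\{y\in\Hin\otimes\Q^D:y_1=0\}$ of the first factor.

Our scheme has variables $y\in W$ and $u_i,v_i\in\widetilde H$, $1\le i\le n_1$. Its first pair is $(y_2,0)$. The others are the $7n_1$ pairs $(L\zeta,\zeta)$ with
$$\zeta=u_i,\quad v_i,\quad u_i+v_i,\quad u_i+Tv_i\ \ (T\in\T),\quad u_i+y.$$
Fix $g\ge0$ on $\F_q^D$ with $\|g\|_p\le1$.

\emph{Step 1.} Let $B$ be the intersection of $W$, reduced modulo $q$, with a translate of a $K$-graph $S$. We claim that, for a suitable $R$,
\begin{equation}\label{abs}
\sum_{y\in B}g(y_2)\le K^3q^{D\beta}.
\end{equation}
The Cartesian power $B^R$ equals $B+U(B+U(B+\cdots))$. Each operation $A\mapsto B+UA$ multiplies by at most $K^2$ the number of translates of $S$ needed to cover. So $K^{2R}$ translates of $S$ cover $B^R$.

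Apply Lemma \ref{graph}(a) with $V=\F_q^{DR}$. It covers $B^R$ by $K^{2R+C}$ translates of $\ba(V)$. On each translate the condition $y_1=0$ singles out a fiber of $a_1$, and $y_2$ is $a_2v$ plus a constant. Applying \eqref{hyp} to translates of $g^{\otimes R}$, we obtain
$$\Big(\sum_{y\in B}g(y_2)\Big)^R\le K^{2R+C'}q^{DR\beta},$$
where $C'$ is independent of $R$. Choosing $R\ge C'$ gives \eqref{abs}.

\emph{Step 2.} Let $E$ be admissible, so that each $\zeta$ takes at most $Q$ values on $E$. Let $E_i$ be the set of values of $(u_i,v_i)$, and $S_i'$ that of $u_i+y$. Put
$$\nu_i(y)=Q^{-2}\big|\{(u,v)\in E_i:u+y\in S_i'\}\big|\le1.$$
Then
\begin{equation}\label{moment}
\sum_Eg(y_2)\le Q^{2n_1}\sum_yg(y_2)\prod_i\nu_i(y)\le Q^{2n_1}\max_i\sum_yg(y_2)\nu_i(y)^{n_1}.
\end{equation}

Fix $i$ and $K$. In this paragraph all constants are absolute. Use Lemma \ref{bsg} to remove $K^C$-graphs from the set of values of $u_i$, until the remainder carries fewer than $Q^2/(2K)$ pairs of $E_i$. At most $K^C$ graphs are removed. If $\nu_i(y)\ge1/K$, then at least $Q/(2K)$ of the removed points $u$ satisfy $u+y\in S'_i$. Hence one of the removed graphs $S$ satisfies
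$$|(S+y)\cap S_i'|\ge Q/(2K^{C+1}).$$
For each $S$, choose a maximal family of such $y$ with the sets $S+y$ disjoint. It has at most $2K^{C+1}$ members, and every other such $y$ differs from a member by an element of $S-S$. Thus $\{\nu_i\ge1/K\}$ is covered by $K^{C_1}$ translates of $K^{C_1}$-graphs, with $C_1$ absolute. By \eqref{abs},
$$\sum_{\nu_i(y)\ge1/K}g(y_2)\le K^{4C_1}q^{D\beta}.$$

Let $n_1$ be the least integer exceeding $4C_1$. Summing over $K=2^j\log^2q$ in \eqref{moment} gives $M_p(q)\le Q^{2n_1}q^{D\beta+o(1)}$. Lemma \ref{transfer}(b) supplies a phase with $n_0=14n_1+4$ functions. It satisfies $\gamma_p\ge m-D\beta$, where $m=m'-2n_1dDR$.

\emph{Step 3.} Replacing a linear solution by a direct sum of $D$ copies, we may suppose that $V=\Q^D\otimes\Q^t$. Take $\Gamma$ from Lemma \ref{graph}(b), with $V'=V$. Let $\E$ be defined by $y\in\ba(\ker a_1)$ and $u_i,v_i\in\Gamma^R$. On $\E$, every $\zeta$ lies in $\Gamma^R$, where $L$ is injective. Since $\dim\E=2n_1dDRt+\dim\ker a_1$, Lemma \ref{digits} gives \eqref{sharp}.
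\end{proof}

\section{The end of the proofs}

\subsection{Proof of Theorem \ref{real}}
Compute integers $m_k$ with $|m_k+2\cdot4^k\xi|\le1$. Let $b_0\in\{0,1\}$ have the parity of $m_0$. For $k\ge1$ let $b_k=m_k-4m_{k-1}+6$, which lies between $1$ and $11$. Take all $\rho_k=1$. Then
$$\alpha=\tfrac12\sum_k4^{-k}b_k=\tfrac12(b_0-m_0)+1-\xi\equiv-\xi\pmod1.$$
Let $D=D_0$. Add to the system of Lemma \ref{machine} unknowns $\Phi:V\to V^D$ and $\Psi:V^D\to V$, with the equation
\begin{equation}\label{factor}
\chi^{\oplus D}=\Phi\Psi.
\end{equation}
In a $K$-solution, $|\chi(V)|^D\le K^C|V|$. Hence
\begin{equation}\label{fiber}
\text{every fiber of $z$ has at most }K^C|V|^{\alpha/D}\text{ points.}
\end{equation}
This is \eqref{hyp} for $(a_1,a_2)=(z,\chi)$, $p=\infty$ and $\beta=\alpha/D$. So $\gamma(P)\ge m-\alpha$.

In the linear solutions of dimension $Dt$, the map $\chi^{\oplus D}$ has rank $\dim V$, so \eqref{factor} can be solved. By \eqref{sharp}, $\gamma(P)\le m-\alpha+\delta$ for every $\delta>0$. Therefore $\gamma(P)=m-\alpha$. \qed

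\subsection{Proof of Theorem \ref{critical}}
Lemma \ref{limit} shows that (iii) implies (i), so only the implication from (i) to (ii) remains. By slowing down an enumeration, we find rationals $0\le\alpha_k\uparrow p-1$ computable in time polynomial in $k$. Write $\theta_k=2^{-k-1}\omega_k$. Define recursively
$$(b_k,\rho_k)=\begin{cases}(1,6)&\text{if }\theta_k+\sum_{l<k}b_l\theta_l\le\alpha_k,\\(0,3)&\text{otherwise.}\end{cases}$$
Then $\alpha=\sum b_k\theta_k\le p-1$. The ratio $\theta_{k+1}/\theta_k$ is $\frac32$ in the first case and $\frac34$ in the second.

If $\alpha<p-1$, there is $c>0$ such that, for large $k$, $\theta_k\le c$ implies $b_k=1$. Then $\theta_k$ is bounded below. Hence $b_k=1$ infinitely often, and the series diverges. This contradiction shows that $\alpha=p-1$.

Consider a $K$-solution of the system of Lemma \ref{machine}, and a fiber $\Omega$ of $\chi$. Choose one preimage $v_i$ of each value of $\chi$. By approximate additivity, the map $(i,v)\mapsto v_i+v$, $v\in\Omega$, is at most $K$-to-one. So $|\Omega|\le K|V|/|\chi(V)|$. By H\"older's inequality and Lemma \ref{machine}(a),
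$$\sum_{v\in\Omega}g(zv)\le\Big(\frac{K|V|}{|\chi(V)|}\Big)^{1-1/p}\big(K^C|\chi(V)|^\alpha|V|\big)^{1/p}\|g\|_p\le K^C|V|\,\|g\|_p.$$
The powers of $|\chi(V)|$ cancel because $\alpha=p-1$. Proposition \ref{main}, with $(a_1,a_2)=(\chi,z)$ and $D=\beta=1$, gives $\gamma_p(P)\ge m-1$.

In the linear solutions, $z(\ker\chi)$ has codimension $t+\dim\ker z\ge(p-\delta)t$. So \eqref{sharp} reads
$$\gamma_{\tilde p}(P)\le m-1-\frac t{\dim V}\Big(\frac{p-\delta}{\tilde p}-1\Big).$$
Letting $\dim V\to\infty$ gives $\gamma(P)\le m-1$, so $\gamma(P)=\gamma_p(P)=m-1$. If $\tilde p<p$, a small $\delta$ gives $\gamma_{\tilde p}(P)<m-1$. Hence $p(P)=p$. \qed

\subsection{Proof of Theorem \ref{five}}
Let the machine have number $\ell$ in a standard enumeration. Take all $\rho_k=1$ and $b_0=1$. For $k\ge1$, put $b_k=0$ if $\ell<k$ and the machine halts within $k$ steps, and $b_k=3$ otherwise. Then $\alpha<1$ if the machine halts, and $\alpha=1$ if it does not.

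Let $D=D_0$. Add to the system the equation \eqref{factor}, as well as unknowns $\Phi':V\to V^D$ and $\Psi':V^D\to V$ with
$$z^{\oplus D}\Phi'=0,\qquad\Psi'\Phi'=1.$$
In a $K$-solution, $\Phi'(V)$ has at least $K^{-C}|V|$ points and lies in $K^C$ fibers of $z^{\oplus D}$. So \eqref{fiber} gives
\begin{equation}\label{obstruction}
|V|^{1-\alpha}\le K^C.
\end{equation}

Form $H,L,Y,Z$ as in \S\ref{third}. By Lemma \ref{machine}(c), we may take $N=\dim H$ independent of $\ell$. Adjoin a summand $H'=\Q^{4N}$ as in Lemma \ref{graph}(a), with a surjection $L':H'\to\Q^{2N-d}$. Put $L_1=L\oplus L'$. For $u,v\in H\oplus H'$, let
$$(U_1,\dots,U_5)=\big(u,\ v,\ u+v,\ u+Zv,\ u+(2+Y)v\big).$$
Since $Y$ is strictly triangular and $Z$ is diagonal with entries $\ge3$, any two of the $U_j$ determine $(u,v)$.

Choose $L_2,\dots,L_5:H\oplus H'\to\Q^{2N}$, each injective on $H$ and surjective on $H'$, such that $(L_jU_j)_{j=1}^5$ is invertible. These are Zariski open conditions, so it suffices to see that each can be met. For the last one we use Rado's theorem: independent vectors can be chosen, $2N$ from each of several subspaces, if any $i$ of the subspaces span at least $2Ni$ dimensions. Modulo the rows of $L_1U_1$, the rows of one of $U_2,\dots,U_5$ span $5N$ dimensions, and those of any two span all $8N$. Suitable rational $L_j$ therefore exist, and can be found by search.

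Apply Lemma \ref{transfer}(a) to the scheme $(L_jU_j,U_j)$. This gives a phase with $n=5$ and $\kappa=7N$; here $m=10N$ and $Q=q^{2N}$. Given $F_j$ as in the definition of $M^*_\infty$, put $G_j(\zeta)=F_j(L_j\zeta,\zeta)$. The sum of $G_j^2$ over any fiber of $L_j$ is at most $1$. So $G_j\le1$ and $\sum G_j^2\le Q$. Writing $\prod_jG_j=\prod_{i<j}(G_iG_j)^{1/4}$ and using H\"older's inequality, we get
\begin{equation}\label{holder}
\sum_{u,v}\prod_jG_j(U_j)\le\prod_j\Big(\sum G_j^{5/2}\Big)^{2/5}\le Q^2.
\end{equation}
Thus $\gamma(P)\ge6N$.

Suppose that the machine halts, and that the left side of \eqref{holder} is at least $Q^2/K$. Let $\tau=(10K)^{-5}$. By the first inequality in \eqref{holder}, the terms in which some $G_j(U_j)<\tau$ contribute at most $5\tau^{1/5}Q^2=Q^2/(2K)$. So at least $Q^2/(2K)$ pairs satisfy $U_j\in S_j:=\{G_j\ge\tau\}$ for all $j$. Each fiber of $L_j$ contains at most $\tau^{-2}$ points of $S_j$. Split $S_1$ into at most $\tau^{-2}$ sets on which $L_1$ is injective, and keep the one carrying the most pairs. Lemmas \ref{bsg} and \ref{graph}(a) give a $K^C$-solution on $V=\F_q$. By \eqref{obstruction}, $K\ge q^c$ for some $c>0$. Hence $\gamma(P)>6N$.

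Suppose that the machine does not halt. In the linear solutions of dimension $Dt$ from Lemma \ref{machine}(b), we have $\dim(\ker z)^D\ge(1-\delta)\dim V$. We can therefore satisfy $\Psi'\Phi'=1$ on a subspace of codimension at most $\delta\dim V$, and all other equations exactly. Let $\Gamma\subset H\otimes V$ come from Lemma \ref{graph}(b). Let $\Gamma'\subset H'\otimes V$ be a generic subspace of dimension $(2N-d)\dim V$.

Then $L_1$ is injective on $\Gamma\oplus\Gamma'$. So is $L_j$ for $j\ge2$: it is injective on $\Gamma$, and it maps $H'\otimes V$ onto the quotient of its target by $L_j\Gamma$, which has dimension at least $\dim\Gamma'$. Lemma \ref{digits}, applied to $\E=(\Gamma\oplus\Gamma')^2$, gives $M_\infty(q)\gtrsim q^{4N-2(r+3)\delta}$. As $\delta$ is arbitrary, $\gamma(P)=6N$. \qed

\section{Cutoff functions and remaining cases}

The theorems are unchanged if the cube is replaced by any smooth compactly supported cutoff $\eta\not\equiv0$, as in \cite{CLTT,CO}. Expanding $\eta$ in a Fourier series bounds the new norm by $C\A_p(\lambda)$. Expanding $1/\eta$ on a small cube, and rescaling, gives the reverse bound. In particular the results apply to the local formulation in \cite{C2}.

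Our arguments do not decide what happens for three or four functions, and the constants $n_0$ and $N$ are large. They also leave open whether $\gamma(P)$ itself, like $p(P)$, can be noncomputable.

\section{Proof of Lemma \ref{machine}}\label{last}

We encode Turing machines by their space-time diagrams, as is usual for tilings. The use of machines to prescribe dimensions of kernels goes back to Grabowski's work on the Atiyah problem \cite{G}. Here we need, in addition, an error which is linear in $\log K$. It arises because the $k$th computation incurs an error polynomial in $k$ and has weight $2^{-k}$.

\subsection{The system}
If $A,B$ are matrices of polynomials in the unknowns, the \emph{clause} ``$Av=0\Rightarrow Bv=0$'' stands for the equation $B=uA$, where $u$ is a new unknown. For linear maps, such a $u$ exists exactly when the implication is true. To each symbol $\mathsf X$ we attach an unknown $z_{\mathsf X}$, and we write $v\in\mathsf X$ for $z_{\mathsf X}v=0$.

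Let $s$ bound both sequences. For $1\le\mu\le s$, put $\K_\mu=\{k:\rho_k\ge\mu\}$ and $\K_{s+\mu}=\{k:b_k\ge\mu\}$. We use symbols $\sJ,\sN,\sM_\mu$, unknowns $z,\chi,h:V\to V$, and unknowns $\psi,\phi_\mu:V^2\to V$, where $1\le\mu\le2s$. The map $h$ acts on $V^2$ componentwise. We impose
\begin{equation}\label{c0}
v\in\sJ,\ hv=\chi v=0\Rightarrow v=0;\qquad zv=0\Rightarrow v\in\sN,\ hv=0;\qquad v\in\sM_\mu\Rightarrow v\in\sJ.
\end{equation}
With $\mu$ ranging over $1\le\mu\le s$, we impose
\begin{equation}\label{c1}
\begin{gathered}
h\phi_\mu=\phi_\mu(h-1);\qquad v\in\sJ^2\Rightarrow\phi_\mu v\in\sM_\mu;\\
v\in\sJ^2,\ \text{all }\phi_\mu v=0\Rightarrow hv=0.
\end{gathered}
\end{equation}
With $\mu$ ranging over $s<\mu\le2s$, we impose
\begin{equation}\label{c2}
\begin{gathered}
h\phi_\mu=\phi_\mu h;\qquad h\psi=\psi(h+1);\qquad v\in\sN^2\Rightarrow\phi_\mu v\in\sM_\mu,\ \psi v\in\sN;\\
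v\in\sN^2,\ \psi v=0,\ \text{all }\phi_\mu v=0\Rightarrow v=0.
\end{gathered}
\end{equation}

The remaining equations force the eigenvalue $k\ge0$ of $h$ to occur in $\sM_\mu$ only if $k\in\K_\mu$. Fix $\mu$ and drop it from the notation. If there is no parameter, take $\ell=0$. Choose a machine with one semi-infinite tape which decides $\K$ within a polynomial time $\tau_k\ge k+1$. Let the color $c(i,j)$ record the content of cell $i\ge0$ at time $j$, together with the state if the head is there. There are rules $f_0,f$ with
$$c(0,j+1)=f_0\big(c(0,j),c(1,j)\big),\qquad c(i+1,j+1)=f\big(c(i,j),c(i+1,j),c(i+2,j)\big).$$
Initially cell $0$ has color $\mathrm{start}$, cell $k+1$ has color $\star$, and cell $k-\ell$ has color $\diamond$ if $\ell<k$. All other cells have the blank color $\square$. The colors of cell $0$ form a set $\Sigma$, disjoint from those of the other cells. If $k\in\K$, then $c(0,\tau_k)=\mathrm{yes}$ and the color $\mathrm{no}$ never occurs. If $k\notin\K$, the same holds with $\mathrm{yes}$ and $\mathrm{no}$ exchanged.

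Introduce, separately for each $\mu$, unknowns $x,y$ and symbols $\sR,\sC_a$, where $a$ runs over the colors. Impose $xy=yx$ and $hx=x(h-1)$. For the initial row, impose
\begin{equation}\label{c3}
\begin{gathered}
v\in\sM\Rightarrow v\in\sC_{\rm start},\ xv\in\sR;\qquad v\in\sR\Rightarrow xv\in\sR,\ (h+1)(h-\ell)v\in\sC_\square;\\
v\in\sR,\ (h+1)v=0\Rightarrow v\in\sC_\star;\qquad v\in\sR,\ (h-\ell)v=0\Rightarrow v\in\sC_\diamond.
\end{gathered}
\end{equation}
For the evolution, impose
\begin{equation}\label{c4}
\begin{gathered}
v\in\sC_a,\ xv\in\sC_b\Rightarrow yv\in\sC_{f_0(a,b)}\quad(a\in\Sigma);\\
v\in\sC_a,\ xv\in\sC_b,\ x^2v\in\sC_c\Rightarrow xyv\in\sC_{f(a,b,c)}.
\end{gathered}
\end{equation}
For the outcome, impose
\begin{equation}\label{c5}
v\in\sC_{\rm no}\Rightarrow v=0;\qquad v\in\sC_a,\ yv=0\Rightarrow v=0\quad(a\in\Sigma\setminus\{\mathrm{yes}\}).
\end{equation}
This completes the system. The parameter $\ell$ occurs only in the coefficients of \eqref{c3}.

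\subsection{Approximate solutions}
Fix a $K$-solution and put $\eps=\log K$. A clause $Av=0\Rightarrow Bv=0$ gives
\begin{equation}\label{clause}
[G,AF,BF]\le[G,AF]+C\eps
\end{equation}
for any maps $F,G$ on a finite set. Let $d_k(\mathsf X)$ be the logarithm of the largest size of a set on which both $z_{\mathsf X}$ and $h-k$ are constant. We consider only $k\le k_0=\lceil\log q\rceil$. All nonzero integers arising below are then invertible modulo $q$. Write $\eps_k=(k+2)^C\eps$, where $C$ may increase from line to line.

We first claim that
\begin{equation}\label{reject}
d_k(\sM)\le\eps_k\qquad\text{if }k\notin\K.
\end{equation}
Let $v$ be the identity map of a set realizing $d_k(\sM)$. Put $\tau=\tau_k$, and for $i+j\le\tau$ put
$$v_{ij}=x^iy^jv,\qquad\zeta_{ij}=z_{\sC_{c(i,j)}}v_{ij}.$$
Induction on $i$, using \eqref{rule}, \eqref{clause} and the two commutation relations, gives
\begin{equation}\label{drift}
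[z_\sR v_{i0}]\le C\tau\eps\ \ (i\ge1),\quad[hv_{i0}-(k-i)v_{i0}]\le C\tau^2\eps,\quad[yv_{ij}-v_{i,j+1}]\le C\tau\eps.
\end{equation}

It follows that $[\zeta_{i0}]\le C\tau^2\eps$ for every $i$. If $i=0$ or $k-i\in\{-1,\ell\}$, this is immediate from \eqref{c3}. Otherwise \eqref{c3} gives $[z_{\sC_\square}(h+1)(h-\ell)v_{i0}]\le C\tau\eps$. By \eqref{rule} and \eqref{drift}, this map differs from $(k-i+1)(k-i-\ell)\zeta_{i0}$ by a map $F$ with $[F]\le C\tau^2\eps$, and the scalar is invertible.

So the tuple of all $\zeta_{i0}$ has $[\,\cdot\,]\le C\tau^3\eps$. Adjoin the other $\zeta_{ij}$ to it, one at a time, in order of increasing $j$. At each step the premises of the relevant clause of \eqref{c4} already belong to the tuple. By \eqref{clause}, \eqref{rule} and the last bound in \eqref{drift}, the step adds at most $C\tau\eps$. Hence the full tuple $\zeta$ satisfies $[\zeta]\le C\tau^3\eps$.

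Now $c(0,\tau)=\mathrm{no}$, and $\mathrm{yes}$ never occurs. By \eqref{c5} we can adjoin $v_{0,\tau},v_{0,\tau-1},\dots,v_{00}=v$ in turn, at a cost of $C\eps$ each. Thus $[v]\le C\tau^3\eps$, which is \eqref{reject}.

For every $k$, \eqref{c0} gives $d_k(\sM_\mu)\le d_k(\sJ)+C\eps$. Together with \eqref{reject}, this yields
\begin{equation}\label{sums}
\sum_{\mu\le s}d_k(\sM_\mu)\le\rho_kd_k(\sJ)+\eps_k,\qquad\sum_{\mu>s}d_k(\sM_\mu)\le b_kd_k(\sJ)+\eps_k.
\end{equation}

Next let $\Omega$ realize $d_{k+1}(\sJ)$, and let $v$ be the identity map of $\Omega^2$. For $\mu\le s$, \eqref{c1} and \eqref{rule} give $[z_{\sM_\mu}\phi_\mu v,(h-k)\phi_\mu v]\le\eps_k$. Hence $[\phi_\mu v]\le d_k(\sM_\mu)+\eps_k$. Since $hv-(k+1)v$ is constant, the last clause of \eqref{c1} gives
$$2d_{k+1}(\sJ)=[hv]\le\sum_{\mu\le s}[\phi_\mu v]+C\eps.$$
Similarly, if $\Omega$ realizes $d_k(\sN)$, then \eqref{c2} gives $[\psi v]\le d_{k+1}(\sN)+\eps_k$ and $[\phi_\mu v]\le d_k(\sM_\mu)+\eps_k$ for $\mu>s$. It also bounds $[v]$ by the sum of these quantities plus $C\eps$. In view of \eqref{sums},
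\begin{equation}\label{rec}
2d_{k+1}(\sJ)\le\rho_kd_k(\sJ)+\eps_k,\qquad2d_k(\sN)\le d_{k+1}(\sN)+b_kd_k(\sJ)+\eps_k.
\end{equation}

Iterating the first inequality gives
$$d_k(\sJ)\le\omega_kd_0(\sJ)+\sum_{l<k}\frac{\omega_k}{\omega_{l+1}}\eps_l.$$
The sum is at most $k\eps_k$ if all $\rho_l=1$. It is at most $C\omega_k\eps$ if all $\rho_l\ge3$, since then $\omega_l\ge(3/2)^l$. In either case, iterating the second inequality in \eqref{rec} gives
$$d_0(\sN)\le\sum_{k<k_0}2^{-k-1}\big(b_kd_k(\sJ)+\eps_k\big)+2^{-k_0}D\log q\le\alpha d_0(\sJ)+C\eps,$$
because $2^{-k_0}D\log q\le1$ for large $q$. By \eqref{c0}, $d_0(\sJ)\le\log|\chi(V)|+C\eps$, and every fiber of $z$ has logarithmic size at most $d_0(\sN)+C\eps$. No constant has depended on $D$, so (a) is proved.

\subsection{Linear solutions}
Fix a large $k_1$ and let $t=2\cdot4^{k_1}$. For $0\le k\le k_1$, the numbers
$$j_k=\omega_kt,\qquad n_k=\sum_{l=k}^{k_1}2^{k-l-1}b_lj_l$$
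are integers. They satisfy $2j_{k+1}=\rho_kj_k$ for $k<k_1$, and $2n_k=n_{k+1}+b_kj_k$, where $n_{k_1+1}=0$.

We describe a basis of $V$. It contains $j_k$ vectors spanning a space $\sJ_k$, and $n_k$ vectors spanning a space $\sN_k$. On both, $h=k$. For each $\mu$ with $k\in\K_\mu$ and each basis vector $v$ of $\sJ_k$, it contains a triangle of vectors $v^\mu_{ij}$, $i+j\le\tau_k$. Here $v^\mu_{00}=v$, the other vectors are new, and $h=k-i$ on $v^\mu_{ij}$. Any number of further basis vectors may be added, with $h=0$.

Put $\sJ=\bigoplus\sJ_k$, $\sN=\bigoplus\sN_k$, and $\sM_\mu=\bigoplus_{k\in\K_\mu}\sJ_k$. For each $\mu$, let $x$ and $y$ increase $i$ and $j$ by $1$ within the $\mu$-triangles. They give $0$ when this would leave the triangle, and on all other basis vectors. Let $\sR$ be spanned by the $v^\mu_{i0}$ with $i\ge1$. Let $\sC_a$ be spanned by those $v^\mu_{ij}$ for which $c(i,j)=a$ in the computation for the corresponding $k$. Let each $z_{\mathsf X}$ be the coordinate projection with kernel $\mathsf X$. Let $z$ be the one with kernel $\sN_0$, and $\chi$ the one with range $\sJ_0$.

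By the relations among the dimensions, there are isomorphisms
$$\sJ_{k+1}^2\to\bigoplus_{\mu\le s}(\sM_\mu\cap\sJ_k)\quad(k<k_1),\qquad\sN_k^2\to\sN_{k+1}\oplus\bigoplus_{\mu>s}(\sM_\mu\cap\sJ_k)\quad(k\le k_1),$$
where the sums are external. Let $\phi_\mu$ and $\psi$ be their components, extended by zero on the other basis vectors. Then \eqref{c0}, \eqref{c1}, \eqref{c2} and the commutation relations hold.

The premises of each clause in \eqref{c3}--\eqref{c5} define a coordinate subspace, so these clauses need only be checked on basis vectors. For \eqref{c3} this is the description of the initial row. In \eqref{c4}, either the vector in the conclusion is zero, or all cells mentioned lie in the triangle and the transition rule applies. Finally, \eqref{c5} holds because $\mathrm{no}$ never occurs, and $c(0,\tau_k)=\mathrm{yes}$ in every triangle.

Thus we have a linear solution with $\rank\chi=t$ and $\ker z\subset\ker\chi$. Moreover $t^{-1}\dim\ker z=\sum_{k\le k_1}2^{-k-1}b_k\omega_k$, which tends to $\alpha$ as $k_1\to\infty$. We may take the same $\tau_k$ for all $\mu$ and $\ell$. If all $\rho_k=1$, the number of basis vectors needed is at most
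$$t\sum_{k\ge0}2^{-k}\big(1+s+2s(\tau_k+1)^2\big)\le D_0t,$$
with $D_0$ independent of $k_1$ and $\ell$. This proves (b) and (c). \qed

\end{document}
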